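\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{key}[definition]{Key Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\bdy}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Siegel domains of equal rank]{Proper holomorphic maps between Siegel domains of equal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

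\begin{abstract}
We extend Tsai's rigidity theorem from bounded symmetric domains to bounded homogeneous domains, and to many Siegel domains that are not homogeneous. A proper holomorphic map between homogeneous Siegel domains of equal rank, the source having no ball factor, is rational and has degree one along every extreme direction. Such a map exists only when the source is a linear section of the target. If the target is symmetric, the map is linear up to an automorphism. The codimension is arbitrary, and no boundary regularity is assumed.
\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{S:intro}

This paper is organized around the following rigidity theorem.

\begin{theorem}\label{T:hom}
Let $D$ and $D'$ be bounded homogeneous domains, of any dimensions, realized as Siegel domains. Let $f:D\to D'$ be a proper holomorphic map. Then $\rank D\leq\rank D'$. If the ranks are equal and no irreducible factor of $D$ is a ball, then:
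\begin{itemize}
\item[$i)$] $f$ is rational, and is projective along every extreme ray of the cone of $D$;
\item[$ii)$] $D$ is linearly isomorphic to the intersection of $D'$ with a linear subspace;
\item[$iii)$] if $D'$ is symmetric, $f$ is a linear embedding followed by an automorphism of $D'$.
\end{itemize}
\end{theorem}

The disc counts as a ball. We call $f$ \emph{projective along} a vector $e$ if
\begin{equation}\label{E:proj}
f(p+te)=f(p)+\frac{t}{1-\beta_e(p)t}\,\bdy_ef(p),\qquad p\in D,\ \im t\geq0,
\end{equation}
for some scalar function $\beta_e$. Thus $f$ sends the lines parallel to $e$ to lines, by M\"obius transformations. The inclusion of a linear section is proper, so $(ii)$ is a necessary and sufficient condition for a proper map to exist.

Suppose that both domains are symmetric and that $D$ is irreducible. Tsai \cite{Ts} proved, confirming a conjecture of Mok, that $f$ is totally geodesic when $\rank D\geq\rank D'\geq2$. Chan \cite{Ch} treated reducible sources. Later work, such as that of Kim, Mok and Seo \cite{KMS} and of Kim \cite{Ki}, lets the rank increase, but both domains remain symmetric. For other Siegel domains, the results closest to ours are Tumanov's \cite{Tu}, which concerns equal dimensions, and Forstneri\v{c}'s \cite{Fo}, which gives the rationality of CR maps between quadrics provided that they are smooth.

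In positive codimension the absence of smoothness is a real difficulty. Alexander's theorem \cite{Al} has no analogue there, and proper maps between balls can be very irregular. Bell's extension theorem, on which Bharali and Janardhanan \cite{BJ} base their unified treatment of equidimensional symmetric domains, is not available either. We do adopt the viewpoint of \cite{BJ}: an argument that needs only coarse boundary geometry and the Schwarz lemma should reach domains with less symmetry. Our proof has three features worth noting.
\begin{itemize}
\item[$a)$] No classification is used. The proof also recovers the theorems of Tsai and Chan.
\item[$b)$] The target may be any Siegel domain, once its \emph{rank} is defined as the largest number of non-zero faces in a chain of faces of its cone.
\item[$c)$] The source need not be homogeneous, and its boundary need not be algebraic.
\end{itemize}

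The main tool is a statement about polydiscs. We write $\Hp$ for the upper half-plane.

\begin{key}\label{K}
Let $D'$ be a Siegel domain and let $f:\Hp^r\to D'$ be a proper holomorphic map, $r\geq2$. Then $\rank D'\geq r$. Suppose that equality holds. Then almost all boundary values of $f$ on $\R^r$ lie in the Shilov boundary of $D'$. For almost every $x'\in\R^{r-1}$, the boundary disc $f(\cdot,x')$ lies in a boundary component of $D'$ that is a ball. The metric that this ball induces on $\Hp$ does not depend on $x'$.
\end{key}

Passing to boundary discs is an idea of Remmert and Stein \cite{RS}, which Mok and Tsai \cite{MT} developed for symmetric domains. We use the last assertion of the Key Lemma as follows.
\begin{itemize}
\item A boundary disc of $D$ lies on many polydiscs. Comparing them shows that its induced metric is invariant under real translations.
\item Along such a disc, $f$ is therefore a quotient of exponential polynomials. This yields a meromorphic extension across real points.
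\item A Taylor expansion at a real point eliminates the exponentials. The Schwarz lemma then forces the degree to be one.
\end{itemize}

These steps require only the following property of the cone. We call a cone \emph{strictly convex} if all its proper non-zero faces are rays.

\begin{definition}
Let $C$ be an open convex cone, containing no line, in a real vector space $V$, and let $r\geq2$. An \emph{$r$-frame} is a linearly independent $r$-tuple $(e_1,\dots,e_r)$ such that $\sum t_je_j\in C$ if and only if every $t_j>0$. A vector $e\neq0$ is \emph{$r$-curved} if it corresponds to a point of $\bdy\Lambda\times\{0\}$ in some linear section of $C$ isomorphic to $\Lambda\times\R_{>0}^{r-2}$, where $\Lambda\subset\R^3$ is a strictly convex cone. The cone $C$ is \emph{$r$-curved} if $V$ is spanned by the $r$-frames that consist of $r$-curved vectors.
\end{definition}

Every strictly convex cone of dimension at least $3$ is $2$-curved. The cone of positive definite $r\times r$ matrices with the sparsity pattern of a graph without isolated vertices is $r$-curved. Most of these cones are not homogeneous. The cones in the second part of Theorem~\ref{T:hom} are further examples (Lemma~\ref{L:hom}).

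\begin{theorem}\label{T:gen}
Let $D$ be a Siegel domain over an $r$-curved cone, let $D'$ be any Siegel domain of rank at most $r$, and let $f:D\to D'$ be a proper holomorphic map. Then $\rank D'=r$, and:
\begin{itemize}
\item[$i)$] $f$ is rational, and is projective along every $r$-curved vector;
\item[$ii)$] $D$ is linearly isomorphic to the intersection of $D'$ with a linear subspace;
\item[$iii)$] if $D'$ is symmetric, $f$ is a linear embedding followed by an automorphism of $D'$;
\item[$iv)$] if no non-zero quadratic form vanishes on all $r$-curved vectors, $f$ is an affine embedding.
\end{itemize}
\end{theorem}

Part $(iv)$ applies, for instance, to the cones $\{(x_0,x):x_0>\|x\|_p\}$ of dimension at least $3$, where $1<p<\infty$ and $p\neq2$. It may be read as a holomorphic counterpart, in any codimension, of the Alexandrov--Zeeman theorem \cite{Ze}.

\begin{remark}
The hypotheses of Theorem~\ref{T:hom} are needed. There are non-rational proper maps between balls. If the rank may increase by one, then $p\mapsto(p,g(p))$ is a proper map into $D\times\Hp$ for every holomorphic $g:D\to\Hp$. One question is left open: outside cases $(iii)$ and $(iv)$, we do not prove that $f$ itself is injective.
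\end{remark}

Section~\ref{S:primer} fixes notation and recalls what we need about cones. Section~\ref{S:bdry} deals with boundary values. The Key Lemma and the proposition derived from it are in Section~\ref{S:essn}. The two theorems are proved in Sections~\ref{S:gen} and~\ref{S:hom}.

\section{A primer on Siegel domains}\label{S:primer}

Let $C\subset V$ be an open convex cone containing no line. Let $U$ be a complex vector space, possibly zero. Let $\Phi:U\times U\to V_\C$ be Hermitian, with $\Phi(u,u)\in\overline C\setminus\{0\}$ for $u\neq0$. For points $p=(z_p,u_p)$ and $q=(z_q,u_q)$ of $V_\C\times U$, put
\[
H(p,q):=\frac{z_p-\overline{z_q}}{2i}-\Phi(u_p,u_q),\qquad h(p):=H(p,p).
\]
The associated \emph{Siegel domain} is $D=\{h\in C\}$, and its \emph{Shilov boundary} is $\Sigma=\{h=0\}$. When $U=0$, it is the \emph{tube} over $C$. We identify $z\in V_\C$ with $(z,0)$. The data of a target $D'$ carry primes, except for $H$ and $h$.

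A direct computation gives
\begin{align}
H(p,p')&=H(p,q)+H(q,p')-h(q)-\Phi(u_p-u_q,u_{p'}-u_q),\label{E:id1}\\
2\re H(p,q)&=h(p)+h(q)+\Phi(u_p-u_q,u_p-u_q).\label{E:id2}
\end{align}
For $q\in\Sigma$, the affine map $\tau_q(p):=(2iH(p,q),u_p-u_q)$ preserves $H$ and sends $q$ to $0$. The dilations $\delta_R(z,u):=(R^2z,Ru)$, $R>0$, are also automorphisms of $D$.

A \emph{face} of $\overline C$ is a convex subcone $F$ such that $x,y\in\overline C$ and $x+y\in F$ imply $x,y\in F$. It satisfies $F=\overline C\cap\spn F$. The \emph{rank} of $D$ is the largest $r$ for which there is a chain of faces $\{0\}=F_0\subsetneq\dots\subsetneq F_r=\overline C$.

Every bounded homogeneous domain is biholomorphic to a Siegel domain over a homogeneous cone \cite{VGP}. Its irreducible factors correspond to those of the cone \cite{Ka}, and balls correspond to half-lines.

\begin{result}[\cite{Vi}; \cite{GIL}, Section 3]\label{R:cones}
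A homogeneous cone $C$ of rank $r$ is the set of products $tt^*$ in a $T$-algebra $\bigoplus_{k,l=1}^r\mathcal A_{kl}$, with $\mathcal A_{kk}=\R e_k$, where $t$ is triangular with positive diagonal. If the diagonal of $t$ is non-negative and has a zero entry, then $tt^*\in\bdy C$. A longest chain of faces of $\overline C$ has $r$ non-zero members. Every extreme ray is carried onto the ray of some $e_k$ by a linear automorphism of $C$.
\end{result}

In particular, our notion of rank agrees with the usual one for homogeneous domains.

\begin{lemma}\label{L:hom}
A homogeneous cone of rank $r\geq2$ has an $r$-frame. If it has no half-line as a direct factor, then it is $r$-curved, and so is every vector spanning an extreme ray.
\end{lemma}
\begin{proof}
Taking $t$ diagonal shows that $(e_1,\dots,e_r)$ is an $r$-frame. Let $k<l$ and $0\neq v\in\mathcal A_{kl}$. Taking $t=\sum t_je_j+sv$, we see that the span of $e_1,\dots,e_r$ and $v+v^*$ meets $C$ in a copy of $\Lambda\times\R_{>0}^{r-2}$. Here $\Lambda$ is the cone of positive definite real $2\times2$ matrices, and $e_k,e_l\in\bdy\Lambda$.

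If no half-line splits off, each index occurs in such a pair $(k,l)$. So each $e_k$ is $r$-curved, and hence so is each extreme vector. Replacing $e_k,e_l$ by any two independent vectors of $\bdy\Lambda$ gives further frames of $r$-curved vectors. Together these frames span $V$.
\end{proof}

\section{The boundary behaviour of maps into Siegel domains}\label{S:bdry}

Let $M$ be a connected complex manifold and $g:M\to\overline{D'}$ a holomorphic map. Write $S(g)$ for the closure of $g(M)$, and $F(g)$ for the smallest face of $\overline{C'}$ containing $h(S(g))$.

\begin{lemma}\label{L:face}
Let $S=S(g)$ and $F=F(g)$. Let $\lambda$ be a real linear functional on $\spn F$ that is non-negative on $F$, extended complex-linearly.
\begin{itemize}
\item[$a)$] For $p,q\in S$, we have $H(p,q)\in\spn_\C F$, and the three terms on the right of \eqref{E:id2} lie in $F$.
\item[$b)$] If $q,q'\in S$ and $\lambda H(q,q')=0$, then $\lambda H(\cdot,q)=\lambda H(\cdot,q')$ on $S$.
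\item[$c)$] The set $h(g(M))$ lies in the relative interior of $F$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $H(g(a),g(b))$ is holomorphic in $a$ and antiholomorphic in $b$. Its values therefore lie in the complex span of its values on the diagonal. The left side of \eqref{E:id2} then lies in $\overline{C'}\cap\spn F=F$, which gives $(a)$.

By the parallelogram law, $U_F:=\{u:\Phi'(u,u)\in F\}$ is a complex subspace, and $\lambda\Phi'$ is positive semidefinite on it. In $(b)$, formula \eqref{E:id2} shows that $\lambda h(q)=0$ and that $u_{q'}-u_q$ is in the kernel of this form. Now use \eqref{E:id1} with $p'=q'$.

If $(c)$ fails at $q=g(a)$, there is a non-zero $\lambda$ as above with $\lambda h(q)=0$. The holomorphic function $\lambda H(g(\cdot),q)$ has non-negative real part and vanishes at $a$, so it vanishes identically. By \eqref{E:id2}, $h(S)\subset F\cap\ker\lambda$. This contradicts the minimality of $F$.
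\end{proof}

Fix, once and for all, a functional $\lambda_0$ that is positive on $\overline{C'}\setminus\{0\}$. Let $\varphi:\Hp\to\overline{D'}$ be holomorphic. Suppose that $F(\varphi)$ is the ray of a vector $e'$, with $\lambda_0(e')=1$, and that $S(\varphi)$ contains a point $q\in\Sigma'$. By Lemma~\ref{L:face}, $\tau_q\circ\varphi=(we',v)$ takes values in
\begin{equation}\label{E:ball}
\{(we',v):\ v\in U_{F(\varphi)},\ \im w>\langle v,v\rangle\},\qquad \langle\cdot,\cdot\rangle:=\lambda_0\Phi'.
\end{equation}
This boundary component is projectively equivalent to a ball. We put
\begin{equation}\label{E:k}
k(t,s):=\lambda_0H(\varphi(t),\varphi(s))=\frac{w(t)-\overline{w(s)}}{2i}-\langle v(t),v(s)\rangle,
\end{equation}
which has positive real part, and
\[
N(t,s):=\bdy_t\bdy_{\bar s}\log k(t,s).
\]
The Kobayashi metric of the ball pulls back to $-N(t,t)|dt|^2$. So the Schwarz lemma reads
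\begin{equation}\label{E:schwarz}
-N(t,t)\leq\frac1{4(\im t)^2}.
\end{equation}
If equality holds everywhere, $\varphi$ is a complex geodesic of the ball. It then parametrizes a piece of an affine line by a M\"obius transformation.

We need Fatou's theorem in the following form; see \cite[Chapters II and III]{SW}.

\begin{result}\label{R:fatou}
Let $\phi$ be a bounded holomorphic function on the tube over a cone $\Gamma\subset\R^n$. There is a function $\phi^*\in L^\infty(\R^n)$ with the following properties.
\begin{itemize}
\item[$a)$] For each $y\in\Gamma$, $\phi(x+i\eps y)\to\phi^*(x)$ for almost every $x$ as $\eps\downarrow0$. If $\phi^*=0$ on a set of positive measure, then $\phi\equiv0$.
\item[$b)$] Let $T_0$ be the tube over the relative interior of a face of $\overline\Gamma$. For each $y\in\Gamma$ and almost every $x$, the functions $\phi(x+i\eps y+\cdot)$ converge locally uniformly on $T_0$. The limit has boundary function $\phi^*(x+\cdot)$.
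\end{itemize}
\end{result}

For an orthant, this is the classical statement about $\Hp^n$. The general case follows by inscribing simplicial cones and using Vitali's theorem.

Result~\ref{R:fatou} applies to any holomorphic map $f=(z',u')$ of the tube into $\overline{D'}$. To see this, take a basis $(\lambda_l)$ of functionals that are positive on $\overline{C'}\setminus\{0\}$, and put $\chi=\prod_l(\lambda_lz'+i)^{-1}$. Both $\chi$ and $\chi f$ are bounded. For almost every $x$, the limit of $\chi$ in $(b)$ has no zeros, by $(a)$ and Hurwitz's theorem. We call the resulting limits of $f$ its \emph{boundary restrictions}. When the face is the ray of $e$, we call them \emph{boundary discs} and write them as $t\mapsto f(x+te)$.

Two consequences will be used repeatedly. First, a boundary restriction of a boundary restriction is almost always a boundary restriction of $f$, since the boundary functions agree. Second, multiplication by powers of $\chi$ gives:
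\begin{itemize}
\item[$(*)$] Let $t_1,\dots,t_m\in\Hp$. If a polynomial in $f(p+t_1e),\dots,f(p+t_me)$ vanishes for almost every real $p$, then it vanishes for every $p$ in the tube.
\end{itemize}

\section{The essential propositions}\label{S:essn}

\begin{proof}[The proof of the Key Lemma]
For $x\in\R^r$ and $I\subset\{1,\dots,r\}$, let $f_I^x$ be the boundary restriction obtained by fixing the variables outside $I$ at $x$. Put $F_I(x)=F(f_I^x)$. For almost every $x$, the sets $S(f_I^x)$ contain $f^*(x)$ and increase with $I$. Hence the faces $F_I(x)$ increase too.

\smallskip
\noindent\textbf{Step 1.} \emph{The faces increase strictly.}

Fix $j$, let $\hat\jmath$ be the complement of $\{j\}$, and write $x=(\sigma,x')$ with $\sigma=x_j$. The map $f_{\hat\jmath}^x$ depends only on $\sigma$, and the disc $\varphi_{x'}:=f^x_{\{j\}}$ only on $x'$. Since $f$ is proper, $f^x_{\hat\jmath}$ takes values in $\bdy D'$. By Lemma~\ref{L:face}$(c)$, $F_{\hat\jmath}$ is a proper face.

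For almost every $\sigma$, we may thus choose a functional $\lambda\neq0$ that is non-negative on $C'$ and zero on $F_{\hat\jmath}$. Pick $q\in S(f^x_{\hat\jmath})$ and put
\[
G_\sigma:=\lambda H(f(\cdot),q).
\]
By \eqref{E:id2}, $\re G_\sigma>0$ on $\Hp^r$. By Lemma~\ref{L:face}$(a)$ and $(b)$, replacing $q$ with $f^*(\sigma,x')$ does not change $G_\sigma$. So, for almost every $x'$,
\begin{equation}\label{E:G}
G_\sigma(t,x')=\lambda H\big(\varphi_{x'}(t),f^*(\sigma,x')\big),\qquad t\in\Hp.
\end{equation}
For almost every $x'$, the left side is not identically zero. Then $\lambda$ does not vanish on $F_{\{j\}}(x)$.

Therefore $F_{\{j\}}(x)\not\subset F_{\hat\jmath}(x)$ for almost every $x$. (This condition is measurable, by Lemma~\ref{L:face}$(c)$.) It follows that $F_I\neq F_{I\cup\{j\}}$ whenever $j\notin I$. Hence $\rank D'\geq r$.

Suppose that equality holds. Then $F_\varnothing=\{0\}$, so $f^*(x)\in\Sigma'$. Moreover, the faces $F_{\{j\}}(x)$ are pairwise distinct rays. Each $\varphi_{x'}$ thus lies in a ball, and has kernels $k_{x'}$ and $N_{x'}$.

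\smallskip
\noindent\textbf{Step 2.} \emph{The kernel $N_{x'}$ is independent of $x'$.}

Let $\mathcal H\subset L^\infty(\R^{r-1})$ be the weak-$*$ closed space of boundary functions of bounded holomorphic functions on $\Hp^{r-1}$. Fix $t\in\Hp$ and put
\[
m(s,x'):=\bdy_t\log k_{x'}(t,s).
\]
As $\re k_{x'}>0$, we have $|m|\leq1/\im t$. The same bound holds for $\bdy_t\log G_\sigma$.

Because $F_{\{j\}}$ is a ray, \eqref{E:G} says that $G_\sigma(\cdot,x')$ is a non-zero constant multiple of $k_{x'}(\cdot,\sigma)$. Hence, for almost every real $\sigma$, the function $m(\sigma,\cdot)$ is the boundary function of $\bdy_t\log G_\sigma(t,\cdot)$. So it belongs to $\mathcal H$.

Now $m$ is bounded and antiholomorphic in $s$, so it is the Poisson integral of its values at real $\sigma$. Thus $m(s,\cdot)\in\mathcal H$ for every $s\in\Hp$. By Cauchy's formula, $x'\mapsto N_{x'}(t,s)$ belongs to $\mathcal H$ for all $t,s\in\Hp$. Its complex conjugate is $x'\mapsto N_{x'}(s,t)$, which also belongs to $\mathcal H$. It is therefore constant almost everywhere. Letting $(t,s)$ run through a countable dense set completes the proof.
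\end{proof}

\begin{proposition}\label{P:geod}
Let $T$ be the tube over a strictly convex cone $\Lambda\subset\R^3$. Let $f:T\times\Hp^{r-2}\to D'$ be a proper holomorphic map, where $\rank D'\leq r$. For each non-zero $e\in\bdy\Lambda$, almost every boundary disc $t\mapsto f(x+te)$ is a complex geodesic of the ball that contains it.
\end{proposition}

\begin{proof}
Let $e_3,\dots,e_r$ be the standard basis of $\R^{r-2}$.

\smallskip
\noindent\textbf{Step 1.} \emph{The induced metric is translation-invariant.}

If $a\in\bdy\Lambda$ is independent of $e$, then $(e,a,e_3,\dots,e_r)$ is an $r$-frame. Each real translate of the tube over this frame is a properly embedded copy of $\Hp^r$. We apply the Key Lemma to all these copies.

For almost every $x\in\R^{r+1}$, the disc $t\mapsto f(x+te)$ lies in a ball. Its kernel $N_x(t,s)$, as a measurable function of $x$, is invariant under translations along $a,e_3,\dots,e_r$. As $a$ varies, these vectors span $\R^{r+1}$. So $N_x$ is almost everywhere independent of $x$. Translating $x$ along $e$ now gives
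\[
N_x(t,s)=\nu(t-\bar s)
\]
for a holomorphic function $\nu$ on $\Hp$ that depends only on $e$. We must show that $\nu(\zeta)=\zeta^{-2}$.

\smallskip
\noindent\textbf{Step 2.} \emph{The discs are quotients of exponential polynomials.}

Choose a zero-free holomorphic function $\kappa$ on $\Hp$ with $-(\log\kappa)''=\nu$. For a disc $\varphi$ as in Step~1, there are zero-free holomorphic functions $\alpha_1,\alpha_2$ such that
\[
k(t,s)=\kappa(t-\bar s)\,\alpha_1(t)\,\overline{\alpha_2(s)}.
\]
Let $E_e$ be the span of the functions $\kappa(\cdot-\bar s)$, $s\in\Hp$. Then $\alpha_1E_e$ is the span of the functions $k(\cdot,s)$.

By \eqref{E:k}, $k$ is obtained by evaluating, on the curve $(1,w,v)$, a non-degenerate Hermitian form with exactly one positive eigenvalue. The span of this curve contains a positive vector, so the form is non-degenerate on that span. Consequently, $\alpha_1E_e$ is exactly the space of affine functions of $\varphi$.

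It follows that $E_e$ has finite dimension, and that each component of $\varphi$ is a quotient of two elements of $E_e$. Differentiation in $\bar s$ shows that $E_e$ is stable under $d/dt$. So its elements, and $\kappa$ itself, are exponential polynomials. In particular, they are entire.

\smallskip
\noindent\textbf{Step 3.} \emph{Meromorphic extension.}

Choose a countable set $\Xi\subset\bdy\Lambda$ of pairwise independent vectors, containing $e$, whose rays are dense in $\bdy\Lambda$. By Fubini's theorem, we can fix a boundary restriction $g:T\to\overline{D'}$ of $f$ with the following property. For almost every $x\in\R^3$, the discs $t\mapsto g(x+ta)$, $a\in\Xi$, satisfy the conclusions of Steps 1 and 2, contain $g^*(x)$ in their closures, and have pairwise distinct rays as faces.

Let $\gamma$ be a component of $g$. Let $a\in\Xi$, and let $\psi_1,\dots,\psi_m$ be a basis of $E_a$. For almost every real $p$, the $2m$ functions
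\[
t\mapsto\psi_l(t),\qquad t\mapsto\gamma(p+ta)\psi_l(t)
\]
are linearly dependent. Dependence is expressed by the vanishing of determinants of values. By $(*)$, it holds for all $p\in T$. By Cramer's rule, there are meromorphic functions $A_l,B_l$ on $T$, with the $B_l$ not all zero, such that
\[
\gamma(p+ta)=\frac{\sum_lA_l(p)\psi_l(t)}{\sum_lB_l(p)\psi_l(t)}.
\]
The right side is meromorphic on $T\times\C$. Since $T$ is convex, it depends only on $p+ta$. Thus $\gamma$ extends meromorphically to the convex tube $T+\C a$.

The determinant identities for the other directions persist on this larger tube. Repeating the argument with two more independent directions extends $g$ meromorphically to $\C^3$.

\smallskip
\noindent\textbf{Step 4.} \emph{The function $\nu$ is rational.}

The polar set of $g$ meets $\R^3$ in a null set. After a real translation, we may assume that $g$ is holomorphic near $0$ and that $x=0$ has the property stated in Step~3. Let $\varphi(t)=g(te)$, and let $k$ be its kernel.

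The face $F(g)$ contains distinct rays, so $F(\varphi)$ is a proper face of it. Choose $\lambda\neq0$ on $\spn F(g)$ that is non-negative on $F(g)$ and zero on $F(\varphi)$. Put $G:=\lambda H(g(\cdot),g(0))$. By Lemma~\ref{L:face}, we have $\re G>0$ on $T$, $G(te)=0$, and
\begin{equation}\label{E:same}
G=\lambda H(g(\cdot),g(\sigma e))\qquad\text{for all small real }\sigma.
\end{equation}

Let $y\in\Lambda$ and let $t\in\Hp$ be small. The function $\zeta\mapsto G(te+\zeta y)$ vanishes at $0$ and has positive real part on $\Hp$. Hence $i\,\bdy_yG(te)>0$. Being holomorphic in $t$, this quantity is constant. So $dG=-i\mu$ along the line $\C e$, where $\mu$ is a real functional that is positive on $\Lambda$ and zero at $e$.

Write points as $te+n$, where $n=(n_1,n_2)$ ranges over the complexification of a real plane complementary to $e$, and $n_2=\mu(n)$. Near $0$,
\[
G(te+n)=-in_2\big(1+O(|n|)\big)+B(t)n_1^J+O(|n_1|^{J+1}),
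\]
with $J\geq2$ and $B\not\equiv0$. If $G$ vanishes on $\{n_2=0\}$, all terms involving $J$ are to be omitted, here and below.

Choose vectors $a_l=e+n^l\neq e$ on rays of $\Xi$, with $n^l\to0$. By strict convexity, $n_2^l>0$. Put $c_l=n_2^l+|n_1^l|^J$. Along a subsequence,
\[
c_l^{-1}G(te+\zeta n^l)\longrightarrow\Gamma(t,\zeta):=-ib_1\zeta+b_2B(t)\zeta^J,\qquad b_1+|b_2|=1,
\]
uniformly for small $t$ and $\zeta$. Note that $\Gamma\not\equiv0$.

For almost every real $x$, the vectors $H(g(x+\zeta a_l),g(x))$, $\zeta\in\Hp$, lie in a single complex line. By continuity, the same holds for $x=\sigma e$, with $\sigma$ real and $\sigma,\zeta$ small. Apply $\lambda$ and $\lambda_0$ to two of these vectors, with $\zeta=t-\sigma$ and $\zeta=t'-\sigma$. Use \eqref{E:same}, divide by $c_l$, and let $l\to\infty$. We get
\[
\Gamma(t,t-\sigma)\,k(t',\sigma)=\Gamma(t',t'-\sigma)\,k(t,\sigma).
\]
By analytic continuation in $\sigma$,
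\[
\nu(t-\bar s)=\bdy_t\bdy_{\bar s}\log\Gamma(t,t-\bar s)
\]
for small $t,s\in\Hp$. For a generic fixed $t$, the right side is a rational function of $\bar s$ with a pole at $\bar s=t$. So $\nu$ is rational and has a pole at $0$.

\smallskip
\noindent\textbf{Step 5.} \emph{Completing the proof.}

The poles of $\nu$ are the zeros of $\kappa$. Thus the exponential polynomial $\kappa$ has finitely many zeros. By Hadamard's theorem, $\kappa(\zeta)=Q(\zeta)\exp(c\zeta)$, where $Q$ is a polynomial with $Q(0)=0$. Hence
\[
-\nu(2iy)\sim\frac{\deg Q}{4y^2}\qquad\text{as }y\to\infty.
\]
By \eqref{E:schwarz}, $\deg Q=1$. Therefore $\nu(\zeta)=\zeta^{-2}$, and equality holds in \eqref{E:schwarz} for almost every boundary disc of $f$ in the direction $e$.
\end{proof}

\section{The proof of Theorem~\ref{T:gen}}\label{S:gen}

Let $W\subset V$ be a subspace that meets $C$, and let $T_W\subset W_\C$ be the tube over $C\cap W$. For each $q\in\Sigma$, the slice $q+T_W$ is closed in $D$, so $f$ is proper on it. Applying the Key Lemma to the slices given by a frame, we find that $\rank D'=r$. We also find that $f(q)\in\Sigma'$ at every $q\in\Sigma$ near which $f$ extends continuously.

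\smallskip
\noindent\textbf{Step 1.} \emph{The map $f$ is projective along each $r$-curved vector $e$.}

Let $\gamma$ be a linear functional of $f$. Fix $t_1,\dots,t_4\in\Hp$ and put $\gamma_l=\gamma(p+t_le)$. Let $W$ be the section in the definition of an $r$-curved vector. By Proposition~\ref{P:geod} and $(*)$, the cross-ratio identity
\begin{equation}\label{E:cross}
(\gamma_1-\gamma_2)(\gamma_3-\gamma_4)(t_1-t_3)(t_2-t_4)=(\gamma_1-\gamma_3)(\gamma_2-\gamma_4)(t_1-t_2)(t_3-t_4)
\end{equation}
holds on every slice $q+T_W$. These slices cover the set $\{h=y\}$ for any $y\in C\cap W$, and this is a set of uniqueness for holomorphic functions. So \eqref{E:cross} holds on $D$.

Thus $t\mapsto\gamma(p+te)$ is constant or M\"obius for every $\gamma$. The non-constant ones have a common pole on the Riemann sphere, since otherwise the sum of two of them would have degree two. This proves \eqref{E:proj}.

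By properness, $\bdy_ef$ has no zeros, so $\beta_e$ is holomorphic. There is no pole in $\{\im t\geq0\}$, so $\im\beta_e\geq0$. By the open mapping theorem,
\begin{equation}\label{E:beta}
\text{if $\beta_e$ vanishes at one point, then $\beta_e\equiv0$.}
\end{equation}

\smallskip
\noindent\textbf{Step 2.} \emph{The map $f$ is rational.}

Use coordinates $z_1,\dots,z_n$ with respect to a basis of $r$-curved vectors, and let $\gamma$ be a component of $f$. A holomorphic function that is rational in each variable separately is rational. So $\gamma(\cdot,u)$ is rational for each $u$. Its degree $d_j\in\{0,1\}$ in $z_j$ is constant for $u$ outside a proper analytic set. It suffices to prove that $\gamma$ is rational in $(z,\zeta)$ when $u=u_0+\zeta u_1$, with $u_0$ outside that set.

For generic $\zeta$, including $\zeta=0$, there is up to scalars exactly one non-zero pair of polynomials $(P,Q)$, of degree at most $d_j$ in each $z_j$, with $P=\gamma Q$. Let $X=\{iM,2iM,3iM\}^n$, with $M$ large. The pair $(P,Q)$ is determined by the linear equations
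\begin{equation}\label{E:grid}
P(R^2\xi)=\gamma(R^2\xi,u)\,Q(R^2\xi),\qquad\xi\in X,
\end{equation}
because a polynomial of degree at most two in each variable that vanishes on $R^2X$ is zero.

For $R\geq2$ and $|\zeta|\leq R$, the points $(R^2\xi,u)$ lie in $\delta_R(K)$ for a fixed compact set $K\subset D$. Their Kobayashi distance from a base point is therefore $O(\log R)$. Apply the Schwarz lemma to the functions $\lambda z'$, where $\lambda$ is positive on $\overline{C'}\setminus\{0\}$. Since $\im\lambda z'$ also bounds a multiple of $|u'|^2$, we get $|f|\leq R^{A}$ at these points, for some constant $A$.

Solve \eqref{E:grid} by Cramer's rule, using a maximal set of rows that are independent at $\zeta=0$. One choice of rows serves for all large $R$. We obtain a coefficient vector $c_R(\zeta)$ that is holomorphic for $|\zeta|\leq R$ and bounded there by a fixed power of $R$. The vector $c_R(0)$ is a non-zero rational function of $R$, so its norm is bounded below by a fixed power of $R$.

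The maps $[c_R]$ are restrictions of a single entire curve $\zeta\mapsto[P:Q]$ in projective space. By Jensen's formula, its Cartan characteristic is $O(\log R)$. Hence the curve is rational. This proves $(i)$.

\smallskip
\noindent\textbf{Step 3.} \emph{The proof of $(ii)$.}

Choose $q\in V\times\{0\}$ at which $f$ is holomorphic. Composing with $\tau_q^{-1}$ and $\tau_{f(q)}$, we may assume that $q=0$ and $f(0)=0$. Write $f=(z',u')$, and put $L=\bdy_zz'(0)$ and $B=\bdy_uu'(0)$.

Near $0$, we have $\im z'=\Phi'(u',u')$ on $\Sigma$. The first-order terms of this identity show that $L$ is real and that $\bdy_uz'(0)=0$. The terms of type $(1,1)$ in $u$ give
\[
L\Phi(u,u)=\Phi'(Bu,Bu).
\]
Also, $h(f(i\eps y))=\eps Ly+O(\eps^2)$ for $y\in V$. If $y\in\bdy C$, properness puts the left side in $\bdy C'$, so $Ly\in\bdy C'$.

Now let $y\in C$, and let $\lambda\neq0$ be non-negative on $C'$. The function $\zeta\mapsto\lambda z'(\zeta y)$ maps $\Hp$ into $\Hp$ and vanishes at $0$. Its derivative $\lambda Ly$ is therefore positive. So $Ly\in C'$.

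By convexity, $L^{-1}(C')=C$. Since $C$ contains no line, $L$ is injective, and hence so is $B$. The map $(z,u)\mapsto(Lz,Bu)$ identifies $D$ with a linear section of $D'$.

\smallskip
\noindent\textbf{Step 4.} \emph{If $\beta_e\equiv0$ for a spanning set of $r$-curved vectors $e$, then $f$ is a linear embedding followed by some $\tau_q^{-1}$.}

Write $\bdy_ef(p)=(a,b)$. Then $f(p)+t(a,b)\in D'$ for all real $t$. The quadratic term of $h$ along this line forces $b=0$, and then the linear term forces $\im a=0$. Being holomorphic in $p$, the vector $a$ is constant. Thus
\[
f(z,u)=(Lz+c(u),v(u)),
\]
where $L$ is real and $c,v$ are entire. After composing with $\tau_{f(0)}$, we have $c(0)=0$ and $v(0)=0$. Polarizing the condition $f(\Sigma)\subset\Sigma'$ gives
\[
L\Phi(u,\tilde u)+\frac{c(u)-\overline{c(\tilde u)}}{2i}=\Phi'(v(u),v(\tilde u)).
\]
Setting $\tilde u=0$ gives $c=0$. Then $\lambda_0\Phi'(v(u),v(\tilde u))$ is sesquilinear in $(u,\tilde u)$. As $\lambda_0\Phi'$ is positive definite, $v$ is linear. Finally, a linear map that is proper on $D$ is injective.

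\smallskip
\noindent\textbf{Step 5.} \emph{The proof of $(iv)$.}

Normalize $f$ as in Step~3. Write $f(z,0)=P(z)/d(z)$, where $d$ is the least common denominator. A generic line in an $r$-curved direction $e$ avoids the common zeros of $P$ and $d$. So \eqref{E:proj} gives $\bdy_e^2P=0$ and $\bdy_e^2d=0$. By hypothesis, the tensors $e\otimes e$ span the symmetric square of $V$. Hence $P$ and $d$ are affine, and
\[
f(z,0)=\frac{(Lz,Ez)}{1+\xi(z)},
\]
where $E$ and $\xi$ are linear and $L$ is real and injective.

For real $x$, the condition $h(f(x))=0$ reads $-\im\xi(x)\,Lx=\Phi'(Ex,Ex)$. If $\im\xi\neq0$, then $L$ maps a half-space into $\overline{C'}$, which is impossible. So $\xi$ is real and $E=0$. Now
\[
|1+\xi(x+iy)|^2\,h(f(x+iy))=L\big(y+\xi(x)y-\xi(y)x\big)
\]
lies in $\overline{C'}$ for all $x\in V$ and $y\in C$. Since $\overline{C'}$ contains no line, $\xi(x)y=\xi(y)x$. Hence $\xi=0$. Part $(iv)$ follows from \eqref{E:beta} and Step~4.

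\smallskip
\noindent\textbf{Step 6.} \emph{The proof of $(iii)$.}

Biholomorphic Siegel domains are linearly equivalent \cite{KMO}. So we may take $D'=\mathbf c(\Omega)$, where $\Omega$ is a Harish-Chandra realization and $\mathbf c$ is the Cayley transform at a maximal tripotent $s$. We use these standard facts \cite{Lo,WK}.
\begin{itemize}
\item The boundary component of a tripotent $c$ lies in $c+V_0(c)$, where $V_0(c)$ is its Peirce $0$-space. The maximal tripotents are the extreme points of $\overline\Omega$, and the isotropy group of $0$ is transitive on them.
\item The map $\mathbf c^{-1}$ is holomorphic near $\overline{D'}$. It carries each component of the form \eqref{E:ball}, and each translate of one by some $\tau_q$, onto a Euclidean ball in an affine subspace. The directions of that subspace are multiples of minimal tripotents. These multiples form an algebraic cone.
\item Put $m(\zeta)=(\zeta-i)/(\zeta+i)$. If $c_1,\dots,c_r$ are orthogonal minimal tripotents with sum $s$, then $\mathbf c\big(\sum m(\zeta_j)c_j\big)=\sum\zeta_jc_j$.
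\end{itemize}

Put $\tilde f=\mathbf c^{-1}\circ f$. By the second fact and Proposition~\ref{P:geod}, Step~1 applies to $\tilde f$ too. So $\tilde f$ is projective along each $r$-curved $e$. The same use of $(*)$ shows that $\tilde f(p+t_1e)-\tilde f(p+t_2e)$ is always a multiple of a minimal tripotent.

\smallskip
\noindent\textbf{Claim.} \emph{Let $(e_j)$ be an $r$-frame of $r$-curved vectors, and suppose that $\tilde f(i\sum e_j)=0$. Then there are orthogonal minimal tripotents $c_j$ such that $\tilde f(\sum\zeta_je_j)=\sum m(\zeta_j)c_j$.}

The coordinate discs through $i\sum e_j$ are mapped projectively and properly into lines through $0$. So the formula holds on each of them, for suitable minimal tripotents $c_j$. Use the $m(\zeta_j)$ as coordinates on the polydisc. By the Schwarz lemma for convex balanced domains \cite[Theorem~8.1.2]{Ru}, the derivative of $\tilde f$ at the centre maps the polydisc into $\Omega$.

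Hence $c_j+\zeta c_l\in\overline\Omega$ for $j\neq l$ and $|\zeta|<1$. This disc lies in the boundary component of $c_j$, so $c_l$ is orthogonal to $c_j$. It follows that $\sum\omega_jc_j$ is an extreme point whenever all $|\omega_j|=1$. In our coordinates, $\zeta\mapsto\tilde f(\zeta\omega)/\zeta$ maps the unit disc into $\overline\Omega$ and takes this extreme value at $0$. It is therefore constant. The Claim follows.

\smallskip
Fix one such frame, with sum $y_0$. By the Claim, after composing $f$ with an automorphism of $D'$, we have $f(ity_0)=its$ for $t>0$.

Let $(e_j)$ be any such frame, with sum $y$. Choose an automorphism $A$ of $D'$ with $Af(iy)=is$, where $A$ is a linear automorphism commuting with the dilations, followed by some $\tau_q$. Apply the Claim to $A\circ f$. It gives tripotents $c_j$ with
\[
\mathbf c^{-1}Af(ity)\longrightarrow\textstyle\sum c_j\qquad\text{as }t\to\infty.
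\]
The Kobayashi distance from $ity$ to $ity_0$ does not depend on $t$. Also, $\delta_R^{-1}A\delta_R$ converges to an automorphism as $R\to\infty$. Hence $Af(ity)$ stays at bounded Kobayashi distance from $its$.

Now $\mathbf c^{-1}(its)$ tends to the extreme point $s$, and no non-constant analytic disc in $\overline\Omega$ passes through $s$. So $\sum c_j=s$. By the third fact, $Af(\sum\zeta_je_j)=\sum\zeta_jc_j$. Thus $\beta_{e_j}(iy)=0$ for each $j$. These frames span $V$, so \eqref{E:beta} and Step~4 give $(iii)$. \qed

\section{The proof of Theorem~\ref{T:hom}}\label{S:hom}

Let $r=\rank D$; we may assume that $r\geq2$. By Lemma~\ref{L:hom}, the cone of $D$ has an $r$-frame. The tube over this frame is a properly embedded copy of $\Hp^r$. The Key Lemma and Result~\ref{R:cones} give $\rank D'\geq r$.

If $D$ has no ball factor, its cone has no half-line factor. By Lemma~\ref{L:hom}, the cone and all its extreme vectors are $r$-curved. When the ranks are equal, Theorem~\ref{T:gen} gives $(i)$--$(iii)$. \qed

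\begin{remark}
Suppose that $D$ and $D'$ are both symmetric. Pass to Harish-Chandra realizations and arrange that $f(0)=0$. After an automorphism of $D$, the Claim applies to any maximal polydisc through $0$. So $f$ is linear and preserves tripotents and their orthogonality. It is thus a homomorphism of Jordan triple systems, and is totally geodesic. This recovers the theorems of Tsai \cite{Ts} and Chan \cite{Ch}.
\end{remark}

\begin{remark}
Part $(ii)$ turns questions of existence into linear algebra. Consider Vinberg's cone
\[
\{(x_0,x_1,x_2,a,b)\in\R^5:\ x_0>0,\ x_0x_1>a^2,\ x_0x_2>b^2\},
\]
which is homogeneous of rank $3$. If it were a section of a symmetric cone of rank $3$, the Jordan determinant would restrict to a non-zero cubic divisible by both $x_0x_1-a^2$ and $x_0x_2-b^2$. This is impossible. So the tube over Vinberg's cone has no proper holomorphic map into a bounded symmetric domain of rank $3$, whatever its dimension. It does embed linearly in a product of two Siegel upper half-spaces of genus two, which has rank $4$.
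\end{remark}

\end{document}
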